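\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[equation]{}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title[$p$-elementary groups of birational automorphisms]
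{$p$-elementary groups of birational automorphisms beyond rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be an $n$-dimensional variety in characteristic $0$ that dominates no
positive-dimensional variety of general type. We bound the rank of a subgroup
$(\ZZ/p)^s\subset\Bir(X)$ in terms of $n$ alone. For large $p$ the bound is
$2n$, which is sharp. For threefolds of Kodaira dimension $0$ we find the exact
maximal rank for all $p$ above an absolute constant. In particular, finite groups
acting faithfully on Calabi--Yau threefolds have bounded order.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a geometrically irreducible variety over a field of characteristic
$0$, and let $\Bir(X)$ be its group of birational self-maps. For $X=\PP^n$ this
is the Cremona group of rank $n$. We are interested in its
\emph{$p$-elementary} subgroups, that is, subgroups $G\simeq(\ZZ/p)^s$ with $p$
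prime, and we write $\rk G=s$.

For the plane Cremona group the possible ranks were found by Beauville
\cite{Be}. For rationally connected threefolds Prokhorov \cite{Pr} proved that
$\rk G$ is at most $7$, $5$, $4$, $3$ for $p=2$, $p=3$, $5\le p\le13$,
$p\ge17$, respectively. After several refinements (see \cite{Xu}, \cite{Lo} and
the references there), the rationally connected case was settled in all
dimensions by Koll\'ar and Zhuang.

\begin{theorem}[{\cite[Prop.~8, Cor.~11]{KZ}}]\label{theorem-KZ}
Let $X$ be rationally connected of dimension $n$ and let $G\subset\Bir(X)$ be a
finite abelian $p$-group. Then $G$ has a subgroup of index at most
$p^{n/(p-1)}$ generated by $n$ elements. In particular, $G$ needs at most
$pn/(p-1)$ generators.
\end{theorem}

This bound is optimal, so we turn to the hypothesis on $X$. The argument of
\cite{KZ} works for other varieties, at the cost of adding the $p$-adic
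valuation of $\chi(\OO_X)$ to the bound. It gives nothing if $\chi(\OO_X)=0$.
Calabi--Yau threefolds are singled out in \cite[\S5]{KZ} as such a case,
together with a conjecture of Moraga that a similar bound holds for them. For an
arbitrary variety there are bounds that depend on the variety \cite{PS},
\cite{Go}.

Some hypothesis is needed, since every finite group acts faithfully on some
curve of general type. We say that $X$ \emph{has no general type quotients} if,
over the algebraic closure, it has no dominant rational map to a
positive-dimensional variety of general type. Rationally connected varieties,
abelian varieties and Calabi--Yau varieties are examples. We show that this
condition suffices.

\begin{theorem}\label{theorem-main}
There are constants $1=C_0\le C_1\le C_2\le\cdots$ with the following property.
Let $X$ be an $n$-dimensional variety with no general type quotients, and let $r$
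be the dimension of the base of its maximal rationally connected fibration. Then
every $p$-elementary subgroup $G\subset\Bir(X)$ satisfies
\begin{equation}\label{eq-main}
\rk G\le\Bigl\lfloor\frac{p\,(n-r)}{p-1}\Bigr\rfloor+2r+\lfloor\log_pC_r\rfloor
\le 2n+\log_pC_n .
\end{equation}
If $p>\max(C_r,\,n-r+1)$, the first bound equals $n+r$. It is attained by
$\PP^{n-r}\times A$, where $A$ is a complex abelian variety of dimension $r$.
\end{theorem}

For threefolds of Kodaira dimension $0$ we can say more. Let $q(X)$ denote the
irregularity of a smooth projective model of $X$.

\begin{theorem}\label{theorem-3}
There is an absolute constant $C$ such that the following holds for every
complex threefold $X$ with $\kappa(X)=0$.
\begin{enumerate}
\item[(i)] Every $p$-elementary subgroup of $\Bir(X)$ has rank at most
$2q(X)+\log_pC$. For $p>C$ the maximal rank is exactly $2q(X)$.
\item[(ii)] If $q(X)=0$, every finite subgroup of $\Bir(X)$ has order at most
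$C$.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) The case $r=0$ of \eqref{eq-main} is Theorem \ref{theorem-KZ}, which we use.
Theorem \ref{theorem-main} does not depend on abundance or on the existence of
minimal models. It has a version for all finite abelian groups, Theorem
\ref{theorem-abelian}.

(ii) Our constants are not explicit: the $C_r$ are computed from the constants
of Hacon, McKernan and Xu in Theorem \ref{theorem-HMX}. We do not obtain sharp
bounds for small $p$, nor the numerical values in Moraga's conjecture.
\end{remark}

Every variety has a largest quotient of general type, possibly a point (Lemma
\ref{lemma-quotient}). This gives a bound with no hypothesis on $X$.

\begin{corollary}
\textup{(i)} For each $n$ there is a constant $C'_n$ such that, if $X$ is any
$n$-fold and $B$ is its largest general type quotient, then every $p$-elementary
$G\subset\Bir(X)$ satisfies
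\[
\rk G\le2(n-\dim B)+\log_p\bigl(C'_n\vol(B)\bigr).
\]
\textup{(ii)} Only finitely many finite groups are fundamental groups of smooth
complex projective threefolds of Kodaira dimension $0$.
\end{corollary}

\begin{proof}
For (i), apply Theorem \ref{theorem-HMX} to the image of $G$ in $\Bir(B)$, and
apply Theorem \ref{theorem-main} to the kernel, using Lemma
\ref{lemma-quotient}(iii). For (ii), apply Theorem \ref{theorem-3}(ii) to the
universal cover.
\end{proof}

The proof studies the quotient $(X\times X)/G$ by the diagonal action. If $G$ is
large, this quotient has large volume, while a Wronskian estimate shows that its
Seshadri constant stays bounded. This forces a fibration whose fibers are not of
general type, and we conclude by induction on the dimension.

The construction of fibrations from small Seshadri constants follows ideas of
\cite{EKL}, \cite{HK}, \cite{Na} and \cite{AI}. The idea of using a determinant
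to compare jets at a general point of a self-product with jets along the diagonal
is not claimed as new either. As far as I recall, a version with Frobenius
neighborhoods occurs in OpenAI's 2026 preprints on abundance and on indices of
Calabi--Yau pairs. No result of those preprints is used here.

\section{Preliminaries}
Having no general type quotients is unaffected by extensions of algebraically
closed fields, as one sees by spreading out and specializing. So we work over
$\CC$. Birational invariants of a variety are those of a smooth projective
model. In particular, $\vol(X)$ is the volume of the canonical class of such a
model. A point counts as a variety of general type, of volume $1$.

\begin{de}\textbf{Fibrations.}
A \emph{fibration} is a dominant rational map $X\dashrightarrow S$ with
irreducible general fibers. By \emph{its fiber} we mean the closure of a very
general fiber. It is \emph{$G$-invariant} if $G$ preserves the subfield
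$\CC(S)\subset\CC(X)$. For finite $G$, the kernel of $G\to\Bir(S)$ then acts
faithfully on the fiber. We use the following four results.
\end{de}

\begin{theorem}[{\cite[Th.~1.1]{HMX}}]\label{theorem-HMX}
For each $d$ there is an integer $h_d\ge1$ such that $|\Bir(F)|\le h_d\vol(F)$
for every variety $F$ of general type of dimension at most $d$.
\end{theorem}

\begin{theorem}[\cite{Ko87}]\label{theorem-additivity}
If the fiber $F$ of a fibration $X\dashrightarrow S$ is of general type, then
$\kappa(X)\ge\dim F+\kappa(S)$.
\end{theorem}

\begin{theorem}[{\cite{Ka98}, \cite[Th.~8.6.1]{Ko07}}]\label{theorem-subadjunction}
Let $V$ be normal and projective, let $\Delta\ge0$ be a $\QQ$-divisor with
$K_V+\Delta$ $\QQ$-Cartier, and let $H$ be an ample $\QQ$-divisor. Let
$F\subset V$ be a subvariety. Assume that, after localizing at the generic point
of $F$, the pair $(V,\Delta)$ is log canonical and has exactly one log canonical
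place, whose center is $F$. Then on the normalization $F^\nu$ we have
$(K_V+\Delta+H)|_{F^\nu}\sim_\QQ K_{F^\nu}+\Theta$ for some $\Theta\ge0$.
\end{theorem}

\begin{theorem}[\cite{Mi}, with \cite{Fl}]\label{theorem-Miyaoka}
Let $V$ be a normal projective variety of dimension $n\ge2$ which is not
uniruled. Let $H$ be a sufficiently large multiple of an ample divisor, and let
$\Sigma$ be the intersection of $n-1$ general members of $|H|$. Then
$\Omega^1_V|_\Sigma$ is nef.
\end{theorem}

\begin{lemma}\label{lemma-quotient}
\textup{(i)} Among the subfields of $\CC(X)$ that are function fields of
varieties of general type there is a largest one, $\CC(B)$. The map
$X\dashrightarrow B$ is a fibration.

\textup{(ii)} A $G$-invariant fibration $X\dashrightarrow S$ with fiber $F$
factors into $G$-invariant fibrations $X\dashrightarrow S'\dashrightarrow S$,
where the fiber of $S'\dashrightarrow S$ is the largest general type quotient of
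$F$.

\textup{(iii)} The fiber of $X\dashrightarrow B$ has no general type quotients.
\end{lemma}

\begin{proof}
A generically finite cover of a variety of general type is of general type. So
we can choose a general type quotient $B$ of maximal dimension with $\CC(B)$
algebraically closed in $\CC(X)$. Let $B'$ be another general type quotient, and
let $B''$ be the image of $X$ in $B\times B'$. The components of the general
fibers of $B''\to B$ cover $B'$, so they are of general type. By Stein
factorization and Theorem \ref{theorem-additivity}, $B''$ is of general type.
Hence $\CC(B')\subset\CC(B'')=\CC(B)$. This proves (i).

For (ii), apply (i) to the geometric generic fiber. The resulting subfield is
unique, so it is stable under all semilinear automorphisms of the function field
of that fiber. Therefore it descends to a subfield of $\CC(X)$, which is stable
under $G$.

For (iii), apply (ii) to $S=B$. Then $S'$ is of general type by Theorem
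\ref{theorem-additivity}, so $S'=B$.
\end{proof}

\begin{lemma}\label{lemma-big}
Let $V$ be projective with terminal $\QQ$-factorial singularities. Let
$\Lambda\subset|H|$ be a linear system of positive dimension without fixed
components. Let $F$ be the fiber of the Stein factorization of the map given by
$\Lambda$.
\begin{enumerate}
\item[(i)] If $F$ is not of general type, then $K_V+\lambda H$ is not big for
small $\lambda>0$.
\item[(ii)] If $F$ is of general type and $K_V$ is pseudo-effective, then
$K_V+\lambda H$ is big for all $\lambda>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu\colon V'\to V$ be a resolution on which the moving part $H'$ of
$\Lambda$ is free. The divisor $\mu^*H-H'$ is exceptional and $V$ is terminal.
So $K_{V'}+\lambda H'\ge\mu^*(K_V+\lambda H)$ for small $\lambda$. The left side
restricts to the canonical class on a very general fiber, and a big class
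restricts to a big class there. This gives (i).

In (ii), $K_{V'}$ is relatively big, so $K_{V'}+NH'$ is big for $N\gg0$. Hence
$K_V+NH$ is big. Now take convex combinations with $K_V$.
\end{proof}

\begin{de}\textbf{Seshadri constant and width.}
Let $U$ be a normal projective variety of dimension $d$ with an ample
$\QQ$-divisor $M$. Fix a countable algebraically closed field $k_0$ over which
all the given data are defined. A point is \emph{very general} if it lies in no
proper closed subset defined over $k_0$. Any two such points are conjugate under
$\Aut(\CC/k_0)$, so the numbers below do not depend on the choice of a very
general point $x$. In $mM$, the integer $m>0$ is always such that $mM$ is
Cartier.

For rational $t>0$ put
\[
\LL_m(t,x)=\{\sigma\in H^0(U,mM)\mid\mult_x\sigma\ge mt\}.
\]
Let $B(t,x)$ be the common zero locus of these spaces for all $m$. It is the base
locus of $\LL_m(t,x)$ for sufficiently divisible $m$, and it grows with $t$. The
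\emph{width} $w(U)=w(U,M)$ is the supremum of the $t$ with $B(t,x)\ne U$. The
\emph{Seshadri constant} $\eps(U)=\eps(U,M)$ is the infimum of
$M\cdot\Sigma/\mult_x\Sigma$ over curves $\Sigma\ni x$. If $x$ is isolated in
$B(t,x)$, then $\eps(U)\ge t$. We also have
\begin{equation}\label{eq-basic}
M^d\le w(U)^d,\qquad M^f\cdot F\ge\eps(U)^f
\end{equation}
for every $f$-dimensional subvariety $F\ni x$. The first inequality comes from
counting conditions. For the second see \cite[Prop.~5.1.9]{La}.
\end{de}

We denote a divisor and its finite pull-backs by the same letter.

\begin{proposition}\label{proposition-gap}
For each $d\ge2$ there is an integer $R_d$ with the following property. Let a
finite abelian group $\Gamma'$ act faithfully on a normal projective variety $V$
of dimension $d$. Let $M$ be an ample $\QQ$-divisor on $V/\Gamma'$, and suppose
that $K_V+\Delta\sim_\QQ cM$ with $\Delta\ge0$ and $c>0$. Let
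$\Gamma\subset\Gamma'$ be a subgroup and put $U=V/\Gamma$. Assume that a rational
number $s_0$ satisfies
\[
\eps(U)<s_0,\qquad R_ds_0<w(U),\qquad R_ds_0c\le1 .
\]
Then $V$ has a $\Gamma'$-invariant fibration whose fiber $\tilde F$ is not of
general type and has dimension $f$ with $0<f<d$. Moreover, the image
$F\subset U$ of $\tilde F$ satisfies $M^f\cdot F\le(R_ds_0)^f$.
\end{proposition}

\begin{proof}
Put $Q=2^{d+2}d\,h_d$ and $R_d=Q^{d-1}$. Let $x\in U$ be very general. The $d$
numbers $\dim_xB(Q^is_0,x)$, $0\le i\le d-1$, are non-decreasing and lie in
$\{1,\dots,d-1\}$. So for some $s=Q^is_0$ with $i\le d-2$ we have
\[
\dim_xB(s,x)=\dim_xB(Qs,x)=:f .
\]
Let $F\ni x$ be a component of $B(s,x)$ of dimension $f$, and put $b=d-f$. Then
$F$ is a component of $B(t,x)$ whenever $s\le t\le Qs$.

\emph{Step 1. For $t>s$, every $\sigma\in\LL_m(t,x)$ vanishes along $F$ to order
at least $m(t-s)$.} This is the differentiation argument of
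\cite[Prop.~2.3]{EKL}. Spread $(x,F)$ out to a family $(x_u,F_u)$, where $u$ runs
over a variety $S$ \'etale over the smooth locus of $U$. Near the given parameter
the spaces $\LL_m(t,x_u)$ form a vector bundle. So $\sigma$ extends to a
holomorphic family $\sigma_u\in\LL_m(t,x_u)$.

A derivative of $\sigma_u$ of order $j$ with respect to $u$ is a section of $mM$
of multiplicity at least $mt-j$ at $x_u$. If $j\le m(t-s)$, it therefore vanishes
on $F_u$. The total space $\mathcal F\subset S\times U$ of the $F_u$ dominates
$U$. Hence, at a general point of $F$, the directions of $S$ span the normal
space of $\mathcal F$. Thus the family $\sigma_u$ vanishes along $\mathcal F$ to
order at least $m(t-s)$, and the claim follows.

\emph{Step 2. $F$ is the fiber of an invariant fibration.} Let $y$ be a very
general point of $F$. It is also very general in $U$. By Step 1 we have
$\LL_m(2s,x)\subset\LL_m(s,y)$, so $B(s,y)\subset B(2s,x)$. Near $y$ the latter
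set equals $F$, and $\dim_yB(s,y)=f$. So $F$ is the only component of $B(s,y)$
through $y$.

Consequently, for every very general $y\in U$ the set $B(s,y)$ has a unique
component $F(y)$ through $y$, and $F(y')=F(y)$ for very general $y'\in F(y)$. By
uniqueness $F(y)$ is defined over $k_0(y)$. So $y\mapsto F(y)$ is a rational map
from $U$ to the Hilbert scheme, with fibers $F(y)$. It is invariant under
$\Gamma'/\Gamma$, because $M$ is. Compose it with $V\to U$ and take the Stein
factorization. We get a $\Gamma'$-invariant fibration of $V$, whose fiber
$\tilde F$ is a component of the preimage of $F$.

\emph{Step 3. $M^f\cdot F\le2^ds^f$.} Take $m$ sufficiently divisible, and let
$P$ be the free part of $\LL_m(2s,x)$ on a resolution. Intersect $b$ general
members of $\LL_m(2s,x)$ with $f$ general members of $|mM|$. Outside $B(2s,x)$ we
get $P^b\cdot(mM)^f$ points. We also get $m^fM^f\cdot F$ isolated points on $F$,
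each of multiplicity at least $(ms)^b$ by Step 1. Isolated points contribute at
most $(mM)^d$ in total \cite[\S12.3]{Fu}. Since $P$ and $M$ are nef and $mM-P$ is
effective, we obtain
\[
P^d\le P^b\cdot(mM)^f\le m^d\bigl(M^d-s^b\,M^f\cdot F\bigr).
\]
Let $E$ be the exceptional divisor of the blow-up of $x$. The class $M-2sE$ is
big, because $2s<w(U)$. By \cite[Th.~11.4.11]{La} and a count of conditions,
\[
\limsup_m P^d/m^d=\vol(M-2sE)\ge M^d-(2s)^d .
\]
Hence $s^b\,M^f\cdot F\le(2s)^d$, as claimed. In particular,
$M^f\cdot F\le(R_ds_0)^f$.

\emph{Step 4. $\tilde F$ is not of general type.} At the generic point of
$\tilde F$ the variety $V$ is smooth, $\Delta$ is zero, and $V\to U$ is \'etale.
There the pull-back of $\LL_m(Qs,x)$ has base locus $\tilde F$, and it has
multiplicity at least $mQs/2$ by Step 1. So its log canonical threshold at this
point is at most $2b/(mQs)$.

Multiply the average of many general members of this system by the threshold.
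Then perturb the result by the usual tie-breaking \cite[\S8.7]{Ko07}. Since
$b<d$, we get an effective $D\sim_\QQ\lambda M$ with $\lambda<2d/(Qs)$ such that
Theorem \ref{theorem-subadjunction} applies to $(V,\Delta+D)$ and $\tilde F$.
Thus
\[
K_{\tilde F^\nu}+\Theta\sim_\QQ\Bigl(c+\frac{2d}{Qs}\Bigr)M|_{\tilde F^\nu},
\qquad\Theta\ge0 .
\]
Let $\Gamma_0\subset\Gamma$ be the stabilizer of $\tilde F$. It acts faithfully
on $\tilde F$, and $\tilde F\to F$ has degree $|\Gamma_0|$. Using $cs\le1/Q$ and
Step 3, we find
\[
\vol(\tilde F)\le\Bigl(c+\frac{2d}{Qs}\Bigr)^f|\Gamma_0|\,M^f\cdot F
\le2^d\Bigl(\frac{2d+1}{Q}\Bigr)^f|\Gamma_0|<\frac{|\Gamma_0|}{h_d}.
\]
By Theorem \ref{theorem-HMX}, $\tilde F$ is not of general type.
\end{proof}

\begin{de}\textbf{Reduction to primitive actions.}
For a finite abelian group $G$, let $\tau_j(G)$ be the least index of a subgroup
generated by $j$ elements, as in \cite{Lo}. Lifting generators shows that
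\begin{equation}\label{eq-tau}
\tau_{i+j}(G)\le\tau_i(N)\,\tau_j(G/N)
\end{equation}
for any subgroup $N\subset G$. We shall prove the following statement by
induction on $n$, starting with $C_0=1$.
\end{de}

\begin{theorem}\label{theorem-abelian}
For each $n$ there is a constant $C_n$ such that $\tau_{2n}(G)\le C_n$ for every
$n$-fold $X$ with no general type quotients and every finite abelian subgroup
$G\subset\Bir(X)$.
\end{theorem}

\begin{definition}
The action of $G$ on $X$ is \emph{primitive} if the fiber $F$ of every
$G$-invariant fibration with $0<\dim F<\dim X$ is of general type.
\end{definition}

\begin{proposition}\label{proposition-reduction}
Assume Theorem \ref{theorem-abelian} in dimensions less than $n$, and let $X$,
$G$ be as in that theorem. Then $\tau_{2n}(G)$ is bounded in terms of $n$, except
possibly when the action is primitive, $X$ is not uniruled, and $q(X)=0$.
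\end{proposition}

\begin{proof}
Suppose that the action is not primitive. Among the $G$-invariant fibrations
$X\dashrightarrow S$ whose fiber $F$ is not of general type, choose one with
$f=\dim F$ minimal. Then $0<f<n$. Take $S'$ as in Lemma
\ref{lemma-quotient}(ii). By Theorem \ref{theorem-additivity}, the fiber of
$X\dashrightarrow S'$ is not of general type. So $S'=S$ by minimality, that is,
$F$ has no general type quotients. Neither has $S$. Now \eqref{eq-tau} gives
$\tau_{2n}(G)\le C_fC_{n-f}$.

Let the action be primitive. If $X$ is uniruled, then its maximal rationally
connected fibration must be constant, so $X$ is rationally connected. Theorem
\ref{theorem-KZ}, applied to the Sylow subgroups, gives
$\tau_n(G)\le\prod_pp^{\lfloor n/(p-1)\rfloor}$.

Finally, let $q(X)>0$, and let $X\dashrightarrow S$ be the Stein factorization
of the Albanese map. Then $\dim S>0$ and $\kappa(S)\ge0$. The fiber is of general
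type by primitivity, so $\kappa(X)\ge n-\dim S$ by Theorem
\ref{theorem-additivity}. Since $X$ is not of general type, primitivity applied
to the Iitaka fibration gives $\kappa(X)=0$. Hence $\dim S=n$, and $X$ is
birational to an abelian variety \cite{Ka81}. The translations in $G$ form a
subgroup generated by $2n$ elements. The quotient embeds in
$\operatorname{GL}_{2n}(\ZZ)$, so its order is bounded by Minkowski's theorem.
\end{proof}

\begin{de}\label{assumption}\textbf{Main assumption.}
After regularizing the action and resolving equivariantly, we are left with the
following situation. The variety $X$ is smooth and projective of dimension $n$.
It is neither uniruled nor of general type, and $q(X)=0$. The finite abelian
group $G\subset\Aut(X)$ acts primitively. Note that $n\ge2$, and that $K_X$ is
pseudo-effective by \cite{BDPP}.
\end{de}

\section{Proof of Theorem \ref{theorem-main}}
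We keep assumption \ref{assumption} and show that $|G|$ is bounded in terms of
$n$. We begin by choosing a convenient model.

\begin{lemma}\label{lemma-model}
For any $c_0>0$ there are a normal projective $G$-variety $\bar X$,
equivariantly birational to $X$, and an ample $\QQ$-divisor $L$ on $Y=\bar X/G$
such that
\[
w(Y,L)\le1,\qquad\eps(Y,L)\ge\frac1{2R_n},\qquad K_{\bar X}+\Delta\sim_\QQ cL .
\]
Here $\Delta$ is effective and $G$-invariant, and $0<c\le c_0$.
\end{lemma}

\begin{proof}
Let $A$ be an effective $G$-invariant ample divisor on $X$. For rational
$\eta>0$ the divisor $K_X+\eta A$ is big. By \cite{BCHM} it has an ample model
$\bar X$, on which $G$ acts. The push-forward $L_\eta=K_{\bar X}+\Delta$ of
$K_X+\eta A$ is ample and descends to $Y$. Since $K_X$ is not big,
$L_\eta^n=\vol(K_X+\eta A)$ tends to $0$ with $\eta$. By \eqref{eq-basic}, so
does $\eps_\eta:=\eps(Y,L_\eta)$.

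Choose a rational $s_0$ with $\eps_\eta<s_0\le2\eps_\eta$, and put $c=R_ns_0$.
For small $\eta$ we have $c\le\min(1,c_0)$. If $w(Y,L_\eta)>c$, then Proposition
\ref{proposition-gap}, applied to $(\bar X,L_\eta)$ with $\Gamma=\Gamma'=G$,
contradicts primitivity. So $w(Y,L_\eta)\le c$, and $L=L_\eta/c$ has the required
properties.
\end{proof}

\begin{de}
Fix such a model with $c_0=1/(201R_{2n})$. Let $X^\circ$ be the smooth locus of
$\bar X$. Put
\[
Z=(\bar X\times\bar X)/G,\qquad M=\mathrm{pr}_1^*L+\mathrm{pr}_2^*L ,
\]
where $G$ acts diagonally. The divisor $M$ is defined on $Y\times Y$, and its
pull-backs carry the natural linearizations. Below, $m$ tends to infinity
through sufficiently divisible integers, with $\bar X$, $G$, $L$ fixed.
\end{de}

\begin{lemma}\label{lemma-count}
Uniformly for $0\le j\le400m$, we have
\[
\dim H^0\bigl(X^\circ,\Sym^j\Omega^1\otimes\OO(2mL)\bigr)^G
\le\binom{j+n-1}{n-1}\Bigl(\frac{(4m)^n}{n!}+O(m^{n-1})\Bigr).
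\]
\end{lemma}

\begin{proof}
Fix $m_0$ such that every character of $G$ occurs in $H^0(\bar X,m_0L)$. Put
$\mathcal E=\Sym^j\Omega^1\otimes\OO((2m+m_0)L)$, a vector bundle on $X^\circ$ of
rank $\rho=\binom{j+n-1}{n-1}$. Multiply the invariant sections by one
eigensection of $m_0L$ for each character. This shows that the dimension in
question is at most $h^0(X^\circ,\mathcal E)/|G|$.

Fix $H=m_1L$ and a curve $\Sigma=H_1\cap\dots\cap H_{n-1}\subset X^\circ$ as in
Theorem \ref{theorem-Miyaoka}. The bundle $\Omega^1|_\Sigma$ is nef of degree at
most $c\,L\cdot\Sigma$. So its maximal slope is at most $c\,L\cdot\Sigma$. In
characteristic $0$ maximal slopes add under tensor products. As $jc\le2m$, the
maximal slope of $\mathcal E|_\Sigma$ is at most $lH^n$, where
$l=\lceil(4m+m_0)/m_1\rceil$. Therefore $h^0(\Sigma,\mathcal E(-aH))$ vanishes
for $a>l$, and it is at most $\rho\,((l-a)H^n+1)$ for $a\le l$.

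Filter the sections of $\mathcal E$ by their successive orders of vanishing along
$H_1$, $H_1\cap H_2$, \dots, $\Sigma$. We get
\[
h^0(X^\circ,\mathcal E)\le\rho\sum_{a=0}^l\binom{a+n-2}{n-2}\bigl((l-a)H^n+1\bigr)
=\rho\Bigl(\frac{l^nH^n}{n!}+O(l^{n-1})\Bigr).
\]
By \eqref{eq-basic}, the degree $L^n$ on $Y$ is at most $1$. So on $\bar X$ we
have $H^n\le m_1^n|G|$, and the lemma follows.
\end{proof}

The next bound is the key point. It does not depend on $G$.

\begin{proposition}\label{proposition-diagonal}
$\eps(Z,M)\le200$.
\end{proposition}

\begin{proof}
Assume the contrary. Put $k=200m$ and $N=\binom{k+2n}{2n}$. By
\cite[Th.~5.1.17]{La}, for large $m$ the space
$H^0(Z,mM)=H^0(\bar X\times\bar X,mM)^G$ generates $k$-jets at a very general
point. Since $G$ is abelian, this space is spanned by eigenvectors of
$G\times G$. Choose eigenvectors $\sigma_1,\dots,\sigma_N$ in it whose $k$-jets
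at that point are independent.

Their Wronskian, given in local coordinates by
$\det(\partial^\alpha\sigma_i)_{|\alpha|\le k}$, is a nonzero section of the
determinant of the bundle of $k$-jets of $mM$ on $X^\circ\times X^\circ$. Its
divisor $D$ is $(G\times G)$-invariant, and
\[
D\sim NmM+aK_{\bar X\times\bar X},\qquad
a=\frac1{2n}\sum_{|\alpha|\le k}|\alpha|\le Nk .
\]
We estimate the multiplicity of $D$ at $(x,x)$, where $x\in\bar X$ is very
general.

\emph{Upper bound.} The divisor $D+a(\Delta\times\bar X+\bar X\times\Delta)$ is
invariant. So it is the pull-back of an effective $\QQ$-divisor on $Y\times Y$
which is $\QQ$-linearly equivalent to $(Nm+ac)M$. Here $ac\le Nm$, and the
quotient map is \'etale at $(x,x)$.

Let $y\in Y$ be the image of $x$. A nonzero section of $lM$ on $Y\times Y$ has
multiplicity at most $2l\,w(Y,L)\le2l$ at $(y,y)$. Indeed, choose a basis of
$H^0(Y,lL)$ whose initial forms at $y$ are linearly independent. The exterior
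products of its elements form a basis of $H^0(Y\times Y,lM)$ with the same
property. Hence
\begin{equation}\label{eq-upper}
\mult_{(x,x)}D\le4Nm .
\end{equation}

\emph{Lower bound.} Suppose that a $G$-invariant section of $mM$ vanishes to
order $j$ along the diagonal. Its leading term is then a $G$-invariant section of
$\Sym^j\Omega^1\otimes\OO(2mL)$ on $X^\circ$. By Lemma \ref{lemma-count},
vanishing to order $2k$ along the diagonal therefore imposes at most
\[
\frac{(2k)^n(4m)^n}{(n!)^2}+O(m^{2n-1})
\]
conditions on $H^0(Z,mM)$. The ratio of this number to $N$ tends to
$\binom{2n}{n}(8/200)^n<1/4$.

So for large $m$ we can change the basis $\sigma_i$ of their span so that at
least $3N/4$ of its elements vanish to order $2k$ at $(x,x)$. This does not
change $D$. Expanding the determinant, we get
\[
\mult_{(x,x)}D\ge\frac{3N}{4}\cdot2k-\sum_{|\alpha|\le k}|\alpha|
\ge\frac{Nk}{2}=100Nm .
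\]
This contradicts \eqref{eq-upper}.
\end{proof}

\begin{lemma}\label{lemma-product}
Let $X\times X\dashrightarrow S$ be a $(G\times G)$-invariant fibration with
$\dim S>0$, whose fiber is not of general type. Then it factors through one of
the two projections.
\end{lemma}

\begin{proof}
Choose a finite-dimensional $(G\times G)$-stable subspace of $\CC(S)$ that
contains $1$ and generates this field. It defines an invariant linear system
$\Lambda\subset|H|$ on $X\times X$ without fixed components. Since $q(X)=0$, we
have $\Pic(X\times X)=\Pic(X)\oplus\Pic(X)$. So
$H\sim\mathrm{pr}_1^*H_1+\mathrm{pr}_2^*H_2$ and
$H^0(H)=H^0(H_1)\otimes H^0(H_2)$. The systems $|H_i|$ are $G$-invariant and have
no fixed components.

If $h^0(H_i)=1$ for some $i$, the fibration factors through the other projection.
Otherwise each $|H_i|$ defines a $G$-invariant fibration of $X$ with
positive-dimensional base. Its fiber is of general type, by primitivity. By Lemma
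\ref{lemma-big}(ii), both divisors $K_X+\lambda H_i$ are big for all
$\lambda>0$. Then so is $K_{X\times X}+\lambda H$, contrary to Lemma
\ref{lemma-big}(i).
\end{proof}

\begin{proposition}\label{proposition-primitive}
Under assumption \ref{assumption} we have $|G|\le(402R_nR_{2n})^{2n}$.
\end{proposition}

\begin{proof}
Assume that $|G|$ is larger. Put $\eps=\eps(Y,L)\ge1/(2R_n)$. The map
$Z\to Y\times Y$ has degree $|G|$, so \eqref{eq-basic} gives
\[
w(Z,M)^{2n}\ge M^{2n}\cdot Z\ge|G|\,\eps^{2n}>(201R_{2n})^{2n}.
\]
By Proposition \ref{proposition-diagonal} and the choice of $c_0$, we can apply
Proposition \ref{proposition-gap} to $V=\bar X\times\bar X$, with
$\Gamma'=G\times G$, the diagonal subgroup $\Gamma$, and $s_0=201$. We get an
invariant fibration whose fiber $\tilde F$ is not of general type and has
dimension $f<2n$. Its image $F\subset Z$ satisfies $M^f\cdot F\le(201R_{2n})^f$.

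By Lemma \ref{lemma-product} we may assume that $\tilde F=\bar X\times W$ for a
subvariety $W$ through a very general point. Let $W'\subset Y$ be the image of
$W$. The map $F\to Y\times W'$ has degree $|G|$, so $M^f\cdot F\ge|G|\,\eps^f$ by
\eqref{eq-basic}. Hence $|G|\le(402R_nR_{2n})^f$, a contradiction.
\end{proof}

Propositions \ref{proposition-reduction} and \ref{proposition-primitive} prove
Theorem \ref{theorem-abelian}. We may take the constants $C_n$ non-decreasing.

Now let $X$ and $G$ be as in Theorem \ref{theorem-main}. The base of the maximal
rationally connected fibration has no general type quotients. By Theorem
\ref{theorem-abelian}, the group that $G$ induces on it has rank at most
$2r+\lfloor\log_pC_r\rfloor$. The kernel acts faithfully on a rationally
connected variety of dimension $n-r$, so Theorem \ref{theorem-KZ} applies to it.
This gives \eqref{eq-main}. Finally, the $p$-torsion subgroup of
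$(\CC^*)^{n-r}\times A$ has rank $n+r$ and acts faithfully on
$\PP^{n-r}\times A$. Theorem \ref{theorem-main} is proved.

\section{Proof of Theorem \ref{theorem-3}}
In this section ``bounded'' means bounded by an absolute constant. A finite cover
is \emph{quasi-\'etale} if it is \'etale in codimension one. A projective
terminal threefold $V$ is \emph{irreducible Calabi--Yau} if $K_V\sim0$ and every
quasi-\'etale cover of $V$ has irregularity $0$. We need the following theorem of
Engel, Filipazzi, Greer, Mauri and Svaldi.

\begin{theorem}[\cite{EFGMS}]\label{theorem-EFGMS}
The $\QQ$-factorial irreducible Calabi--Yau threefolds that admit a morphism
onto a curve or a surface form a bounded family.
\end{theorem}

\begin{proposition}\label{proposition-CY}
If $V$ is an irreducible Calabi--Yau threefold, then the finite subgroups of
$\Bir(V)$ have bounded order.
\end{proposition}

\begin{proof}
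It suffices to bound abelian subgroups $G$. Indeed, a finite $p$-group has a
normal abelian subgroup $A$ equal to its own centralizer, so its order is at most
$|A|\cdot|\Aut(A)|$. If $G$ acts primitively, apply Proposition
\ref{proposition-primitive} to a smooth equivariant model.

Otherwise, take a small $\QQ$-factorialization of $V$. By Lemma
\ref{lemma-big}(i) it carries a nonzero mobile divisor $D$ that is not big. Run
the log minimal model program for $\lambda D$ with $\lambda$ small. Since $D$ is
mobile, the program consists of flops. By log abundance \cite{KMM}, the resulting
model has a morphism onto a curve or a surface. So by Theorem
\ref{theorem-EFGMS} we may assume that $V$ has a very ample divisor $H$ with
$H^3$ and $h^0(H)$ bounded.

Let $V'\to V$ be a resolution. As $q(V)=0$, the group $\Cl(V)$ embeds in the
quotient of $H^2(V',\ZZ)$ by the classes of exceptional divisors. Resolving in
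families shows that the rank and the torsion of $\Cl(V)$ are bounded.

Birational self-maps of the minimal model $V$ are isomorphisms in codimension
one, so $G$ acts on $\Cl(V)$. By Minkowski's theorem, a subgroup of bounded index
fixes the class of $H$. This subgroup lies in the projective stabilizer of $V$ in
the embedding by $|H|$. The stabilizer is finite, because $V$ is not uniruled.
Its order is bounded, because these stabilizers are fibers of a group scheme of
finite type over a finite union of Hilbert schemes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-3}]
Let $G\subset\Bir(X)$ be finite and put $q=q(X)$. By the equivariant minimal
model program and abundance in dimension three, we may assume that $X$ is
projective and terminal, $K_X\sim_\QQ0$, and $G\subset\Aut(X)$.

Quasi-\'etale covers of $X$ have irregularity at most $3$ \cite{Ka81}. Choose one
with maximal irregularity and trivial canonical class, and let $\tilde X$ be its
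Galois closure over $X/G$. It is a compositum of quasi-\'etale covers of $X$, so
it is again such a cover, with the same two properties. Let $\tilde G$ and $N$ be
the Galois groups of $\tilde X$ over $X/G$ and over $X$. Then $G=\tilde G/N$.

If $q(\tilde X)=0$, then $q=0$ and $|\tilde G|$ is bounded by Proposition
\ref{proposition-CY}. So assume that $q(\tilde X)>0$. By \cite[Th.~8.3]{Ka85},
the Albanese map $\tilde X\to A$ becomes a product $F\times A'\to A'$ after an
isogeny $A'\to A$. By maximality $q(F)=0$. So $F$ is a point or a K3 surface,
possibly with Du Val singularities.

Let $\bar G$ and $\bar N$ be the images of $\tilde G$ and $N$ in $\Aut(A)$. The
kernel of $\tilde G\to\bar G$ acts faithfully on $F$. Automorphisms of a smooth
K3 surface act faithfully on its second cohomology, so this kernel is bounded.
Hence the kernel of $G\to\bar G/\bar N$ is bounded too.

The translations in $\bar G$ form a subgroup $T$ of bounded index. The linear
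parts of the elements of $\bar N$ form a group $\Phi$ of bounded order. Put
$\nu=\sum_{\varphi\in\Phi}\varphi$. The abelian subvariety $\nu(A)$ has dimension
$\dim H^0(A,\Omega^1)^\Phi=q$. So the subgroup $\nu(T)\subset T$ is generated by
$2q$ elements.

For $t\in T$ and $\varphi\in\Phi$, the translation $\varphi(t)-t$ is a commutator
of $t$ with an element of $\bar N$. It therefore lies in $\bar N$. Thus
$|\Phi|\,t\equiv\nu(t)$ modulo $T\cap\bar N$. The group
$T/(\nu(T)+T\cap\bar N)$ is then killed by $|\Phi|$ and has at most $6$
generators, so it is bounded. We conclude that $\bar G/\bar N$ has a subgroup of
bounded index generated by $2q$ elements. This proves (ii) and the inequality in
(i).

It remains to see that rank $2q$ occurs. The variety $F$ has no vector fields, so
the vector fields on $F\times A'$ are those of $A'$. The deck transformations of
$F\times A'\to\tilde X$ act on $A'$ by translations, so they fix these fields.
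Hence $H^0(\tilde X,T_{\tilde X})\simeq H^0(A,T_A)$. Taking $N$-invariants gives
$\dim\Aut^0(X)=q$. Since $X$ is not uniruled, $\Aut^0(X)$ is an abelian variety,
and its $p$-torsion has rank $2q$.
\end{proof}

\end{document}
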